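# On the faces of random polytopes in high-dimensional convex bodies

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $K_N$ be the convex hull of $N$ independent points drawn from an arbitrary convex body, or log-concave measure, in $\mathbb R^n$. We prove that the face numbers of $K_N$ undergo the Donoho–Tanner phase transition, at the Gaussian location, whenever $\log N=o(n)$. We also show that $K_N$ is $cn/\log(eN/n)$-neighborly, which is the optimal order, and that for $N$ proportional to $n$ its neighborliness is that of a Gaussian polytope up to $o(n)$. In the proportional range the sharp results follow from a comparison between log-concave and Gaussian matrices on arbitrary sets.

## 1. Introduction and notation

Convex hulls of random samples are classical objects of geometric probability. In high dimension, the guiding expectation is that a random polytope in any convex body resembles a Gaussian one. For metric quantities much is known. Dafnis, Giannopoulos and Tsolomitis [DGT] described the asymptotic shape of such polytopes. Alonso-Gutiérrez, Dafnis, Hernández Cifre and Prochno [ADHP] proved that their expected mean outer radii have the Gaussian order for $n\le N\le e^{\sqrt n}$.

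The mean radii average over subspaces chosen independently of the sample. The faces are more delicate, since their supporting directions are selected by the sample itself. For Gaussian polytopes, Vershik and Sporyshev [VS] and Donoho and Tanner [DT1, DT2] found a sharp transition: below an explicit value of $k$ almost every set of $k$ points spans a face, and above it almost none does. The same transition governs the recovery of sparse vectors by linear programming.

Donoho and Tanner [DT3] conjectured that this phenomenon is universal. For $N$ proportional to $n$ and matrices with independent entries, universality was proved by Bayati, Lelarge and Montanari [BLM] and by Oymak and Tropp [OT]. Among convex bodies, independence of the coordinates allows only parallelepipeds. The results for independent rows in [ASH] concern the transposed model. The comparison theorems of [HL, MS] assume that all relevant marginals are nearly normal, which fails in general.

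For arbitrary convex bodies, the closest result we know is due to Adamczak, Litvak, Pajor and Tomczak-Jaegermann [ALPT]. They obtained neighborliness of order $n/\log^2(eN/n)$ when $\log N$ is at most a small power of $n$. They also showed that the square is unavoidable in the restricted isometry property which they use. For face numbers of much larger samples see [BP, Pa].

Our aim is to locate the transition exactly, for every convex body and every subexponential $N$.

We write $|\cdot|$ for the Euclidean norm and for volume, and $h_U$ for the support function of a set $U$. Throughout, $\mu$ is a probability measure on $\mathbb R^n$ with a log-concave density, for instance the uniform measure on a convex body. Affine maps preserve the faces of a convex hull, so we assume that $\mu$ is *isotropic*: it has mean zero and identity covariance. Let $X,X_1,\dots,X_N$, with $N\ge n+2$, be independent with law $\mu$, and put
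$$K_N=\operatorname{conv}\{X_1,\dots,X_N\},\qquad S_N=\operatorname{conv}\{\pm X_1,\dots,\pm X_N\}.$$
Let $f_j(K_N)$ be the number of proper $j$-dimensional faces. Let $\operatorname{nb}(K_N)$ be the largest $k$ such that every $k$ of the points form the vertex set of a face.

Limits are taken as $n\to\infty$, and $\mu,N,k$ may depend on $n$ arbitrarily. "With high probability" means with probability tending to one, and $o_P$ refers to convergence in probability. The letters $c,C$ denote positive constants, absolute unless other parameters have been fixed.

For a standard normal variable $g$ and real $0<k\le N$, set
$$\psi(k,N)=\min_{\tau\in\mathbb R}\big\{k(1+\tau^2)+(N-k)\,\mathbb E(g-\tau)_+^2\big\}.$$
This function is continuous, homogeneous of degree one and strictly increasing in $k$. The *Donoho–Tanner threshold* $k_*=k_*(n,N)$ is the solution of $\psi(k_*,N)=n$. It satisfies $2n-N\le k_*\le n$. Since $\log\mathbb E(g-\tau)_+^2\sim-\tau^2/2$ as $\tau\to\infty$,
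$$k_*\sim\frac{n}{2\log(N/n)}\qquad\text{when }N/n\to\infty .$$

Our main result is the following.

**Theorem 1.1.** *Let $\log N=o(n)$, $1\le k\le N$ and $\varepsilon\in(0,1)$. Then, in probability,*
$$\frac{f_{k-1}(K_N)}{\binom Nk}\longrightarrow\begin{cases}1&\text{if }k\le(1-\varepsilon)k_*,\\ 0&\text{if }k\ge(1+\varepsilon)k_*.\end{cases}$$

The statement fails for $N=e^n$ (Remark 4.1). If all sets of $k$ points are required to span faces, we have:

**Theorem 1.2.** (a) *For every $N$, with probability at least $1-2e^{-n/2}$,*
$$\operatorname{nb}(K_N)\ge\Big\lfloor\frac{cn}{\log(eN/n)}\Big\rfloor .$$
*The same holds for $S_N$, for sets of vertices without antipodal pairs.*

(b) *If $N/n$ stays in a compact subset of $(1,\infty)$, then $\operatorname{nb}(K_N)=\nu(n,N)+o_P(n)$, where $\nu(n,N)$ is a median of $\operatorname{nb}$ for the Gaussian polytope.*

The order in (a) is optimal for $K_N$ by Theorem 1.1, and for $S_N$ by [LN]. We do not determine the best constant in (a) when $N/n\to\infty$.

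Let $A$ be the $n\times N$ matrix with columns $X_i$, and let $G$ be an independent matrix of the same size with independent standard normal entries. In the proportional range the sharp statements come from a general principle, which needs no convexity or regularity of the set involved.

**Theorem 1.3.** *If $N=O(n)$, then for any non-empty sets $T\subset B_2^N$,*
$$\inf_{t\in T}|At|=\mathbb E\inf_{t\in T}|Gt|+o_P(\sqrt n).$$

Its proof has two main steps. We show that the failure of normality of all marginals of $\mu$ is detected by only $e^{o(n)}$ vectors. We then show that some near-minimizer $At$ is almost orthogonal to these vectors. For $N\gg n$ we argue differently, through the Cramér transform of $\mu$. Both arguments rely on the recent solution of the Kannan–Lovász–Simonovits conjecture.

Section 2 collects the known results that we use, and Section 3 contains the lemmas for Theorems 1.1 and 1.2. These theorems are proved in Section 4. Section 5, which does not depend on Section 4, proves Theorem 1.3.

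## 2. Further notation and known results

If $|v|=1$, then $Av$ and its orthogonal projections are isotropic and log-concave. We use the standard facts that one-dimensional isotropic log-concave densities are bounded by $1$, and that $\|\langle u,X\rangle\|_q\le C(q/p)\|\langle u,X\rangle\|_p$ for $q\ge p\ge1$. Put
$$\Lambda(\xi)=\log\mathbb Ee^{\langle\xi,X\rangle},\qquad\Lambda^*(x)=\sup_\xi\{\langle\xi,x\rangle-\Lambda(\xi)\}.$$
The domain of $\Lambda$ is open.

**Theorem 2.1** (Klartag–Lehec [KL]). *The density of $\mu$ is at most $C^n$.*

**Theorem 2.2** ([BKL]; see also [BK]). *For locally Lipschitz $f$, $\operatorname{Var}f(X)\le C\,\mathbb E|\nabla f(X)|^2$.*

The case of quadratic forms is due to Letwin [Le]. By duality, isotropy and this case give
$$|\mathbb E[Xf(X)]|\le\|f(X)\|_2,\qquad\big\|\mathbb E[(XX^T-\mathrm{Id})f(X)]\big\|_{\rm HS}\le C\|f(X)\|_2.\tag{2.1}$$

**Proposition 2.1** (Paouris [P]). *Let $h_{Z_q}(u)=\|\langle u,X\rangle\|_q$, and let $\theta$ be uniform on $S^{n-1}$. For integers $1\le q<n$, up to absolute constants,*
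$$\big(\mathbb E|X|^{-q}\big)^{-1/q}\simeq\sqrt{n/q}\,\big(\mathbb Eh_{Z_q}(\theta)^{-q}\big)^{-1/q}.$$

**Proposition 2.2** ([ALPT]). *For $\alpha\ge1$ and $\delta>0$ there is $\theta>0$ such that, if $N\le\alpha n$, then with high probability $\big||Av|^2-n|v|^2\big|\le\delta n|v|^2$ for all $v$ with at most $\theta n$ non-zero coordinates.*

The concentration of the norms $|X_i|$ required in [ALPT] follows from Theorem 2.2. Splitting the columns into blocks, we find $M=M(\alpha)\ge1$ such that the event
$$\mathcal B=\{\|A\|_{\rm op}\le M\sqrt n\}$$
has high probability. We also arrange that $\mathbb E\|G\|_{\rm op}^2\le M^2n$.

For a closed convex cone $\mathcal C\subset\mathbb R^N$, let $\mathrm{sd}(\mathcal C)$ be the expected squared distance from a standard Gaussian vector to the polar cone.

**Proposition 2.3** (Gordon [Go]; [ALMT]). *One has $\mathbb E\inf_{t\in\mathcal C\cap S^{N-1}}|Gt|\ge\sqrt{n-1}-\sqrt{\mathrm{sd}(\mathcal C)}$. If $(\mathrm{sd}(\mathcal C)-n)/\sqrt N\to\infty$, then $\ker G\cap\mathcal C\ne\{0\}$ with high probability.*

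The sample is almost surely in general position, so $K_N$ is simplicial. By separation, $X_1,\dots,X_k$ span a face if and only if $\ker A\cap\mathcal C_k=\{0\}$, where
$$\mathcal C_k=\Big\{v\in\mathbb R^N:\ \sum_iv_i=0,\ v_j\ge0\text{ for }j>k\Big\}.$$
The squared distance from $(g_i)$ to the polar of $\mathcal C_k$ is the minimum of $\Theta(\tau)=\sum_{i\le k}(g_i-\tau)^2+\sum_{j>k}(g_j-\tau)_+^2$. This function is $2k$-strongly convex. At the minimizer of $\mathbb E\Theta$, its derivative has mean zero and variance at most $4N$. Hence
$$\psi(k,N)-N/k\le\mathrm{sd}(\mathcal C_k)\le\psi(k,N).\tag{2.2}$$

Next, let $V_j=X_1+\dots+X_j$ and $D_j=\frac n2\log(2\pi ej)-\operatorname{Ent}(V_j)\ge0$, where $\operatorname{Ent}$ is differential entropy. Theorem 2.1 gives $D_1\le Cn$. The entropy jump theorem of Ball and Nguyen [BN], with the spectral gap of Theorem 2.2, states that $D_{2j}\le(1-c)D_j$. Also $D_{qj}\le D_j$ by the entropy power inequality, and $\operatorname{Ent}(V_j)$ increases with $j$. Therefore
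$$D_j/n\to0\quad\text{as }j\to\infty,\text{ uniformly in }n\text{ and }\mu.\tag{2.3}$$

Finally, let $\operatorname{dep}(x)$ be the infimum of $\mu(H)$ over closed half-spaces $H\ni x$.

**Proposition 2.4** (Hayakawa–Lyons–Oberhauser [HLO]). *If $m\ge3n/\operatorname{dep}(x)$, then $x\in\operatorname{conv}\{X_1,\dots,X_m\}$ with probability at least $1/2$.*

## 3. Some auxiliary lemmas

We first show that tilting $\mu$ affects few eigenvalues of its covariance. For linear tilts, the differential inequality in the proof is the strong self-concordance estimate of [LLV].

**Lemma 3.1.** *Let $W$ be a convex polynomial of degree at most two with $\mathbb Ee^{-W(X)}<\infty$. For $0\le s\le1$, let $\mathbb E_s$ and $\Sigma_s$ be the expectation and covariance under the probability measure proportional to $e^{-sW}\mu$. Then*
$$\|\log\Sigma_s\|_{\rm HS}^2\le Cs\,(\mathbb E_0W-\mathbb E_sW).$$
*Consequently, for $0<\delta<1$,*
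$$\mathbb P\big(|X|^2\le(1-\delta)n\big)\le e^{-c\delta^3n}.\tag{3.1}$$

*Proof.* Under the tilted measure, $Z=\Sigma_s^{-1/2}(X-\mathbb E_sX)$ is isotropic and log-concave, and
$$\Sigma_s^{-1/2}\Sigma_s'\Sigma_s^{-1/2}=-\mathbb E_s\big[(ZZ^T-\mathrm{Id})(W-\mathbb E_sW)\big].$$
By (2.1), this matrix has Hilbert–Schmidt norm at most $C\sqrt{\operatorname{Var}_sW}$. In an eigenbasis of $\Sigma_s$, its diagonal entries are the logarithmic derivatives of the eigenvalues. Thus $\|\log\Sigma_s\|_{\rm HS}\le C\int_0^s\sqrt{\operatorname{Var}_rW}\,dr$. The first claim follows from Cauchy–Schwarz and $\frac d{dr}\mathbb E_rW=-\operatorname{Var}_rW$.

For $W=|x|^2/2$ we obtain $\mathbb E_s|X|^2\ge n+\operatorname{tr}\log\Sigma_s\ge n(1-C\sqrt s)$. Integration gives $\log\mathbb Ee^{-s|X|^2/2}\le-\frac{sn}2(1-C\sqrt s)$. Now use Markov's inequality with $\sqrt s=\delta/(2C)$. ∎

The next lemma replaces the Euclidean restricted isometry property by one in a norm adapted to $\mu$. For independent entries such a change of norm appears in [FL]. The construction of the set $U$ below is that of Letwin and Mikulincer [LM]; see also [GPT].

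**Lemma 3.2.** *There is $c_0>0$ with the following property. Suppose that $k_0=\lfloor c_0n/\log(eN/n)\rfloor\ge1$, and fix a set $I$ of at most $c_0n$ indices. With probability at least $1-2e^{-n/2}$,*
$$|v|\le\frac C{\sqrt{k_0}}\sum_{j\notin I}|v_j|\qquad\text{for all }v\in\ker A.$$

*Proof.* By Theorem 2.1, $(\mathbb E|X|^{-q})^{-1/q}\simeq\sqrt n$ for $q\le n/2$. For $q\le n/4$, Proposition 2.1 and $h_{Z_{2q}}\le Ch_{Z_q}$ then give
$$\mathbb Eh_{Z_q}(\theta)^{-q}\ge(C\sqrt q)^{-q},\qquad\mathbb Eh_{Z_q}(\theta)^{-2q}\le(c\sqrt q)^{-2q}.$$
By the Paley–Zygmund inequality, the symmetric convex set $\{h_{Z_q}\le C\sqrt{qn}\}$ has Gaussian measure at least $e^{-Cq}$. By the Gaussian correlation inequality [R], the intersection of these sets over dyadic $q\le n/4$ has Gaussian measure at least $e^{-Cn}$. Dividing it by $\sqrt n$, we get a symmetric convex body $U$ with $|U|^{1/n}\ge c/\sqrt n$ and
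$$\|\langle u,X\rangle\|_q\le C\max\{\sqrt q,q/\sqrt n\}\qquad(u\in U,\ q\ge1).$$
Expanding the exponential shows that $\Lambda(su)\le Cs^2$ for $u\in U$ and $|s|\le c\sqrt n$.

Fix a unit vector $v$. Chernoff's bound, applied on a $\frac12$-net of $U$ in its own norm with at most $5^n$ points, gives $\mathbb P(h_U(Av)>C\sqrt n)\le e^{-n}$. Theorem 2.1 and Santaló's inequality give
$$\mathbb P\big(h_U(Av)<\eta\sqrt n\big)\le C^n|\eta\sqrt n\,U^\circ|\le(C'\eta)^n,$$
which is at most $e^{-n}$ for a small absolute $\eta$.

The unit vectors with at most $k_0$ non-zero coordinates outside $I$ have a $\theta$-net of size $(eN/k_0)^{k_0}(3/\theta)^{2c_0n}$. Take $\theta$ to be a small absolute constant, and then $c_0$ so small that this size is at most $e^{n/2}$. The usual approximation argument shows that, with the stated probability,
$$c\sqrt n|v|\le h_U(Av)\le C\sqrt n|v|$$
for all vectors with such a support.

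Let $v\in\ker A$. Split the indices outside $I$ into blocks $I_0,I_1,\dots$ of size $k_0$, in decreasing order of $|v_j|$. Then $\sum_{l\ge1}|v_{I_l}|\le k_0^{-1/2}\sum_{j\notin I}|v_j|$. The identity $Av_{I\cup I_0}=-\sum_{l\ge1}Av_{I_l}$ bounds $|v_{I\cup I_0}|$ by a constant multiple of the same quantity. ∎

In the proportional range we need to turn approximate linear relations into exact ones while keeping most of their signs.

**Lemma 3.3.** *Fix $\varepsilon\in(0,\frac12)$ and $\alpha$, and let $(1+2\varepsilon)n\le N\le\alpha n$. Put $m_-=\lfloor(1-\varepsilon)n\rfloor$, $m_+=\lceil(1+\varepsilon)n\rceil$ and $m=m_+-m_-$. There is $\eta>0$ such that the following holds with high probability.*

*For every unit vector $t$ with $|At|\le\eta\sqrt n$, the set $J_0$ of its $m_-$ largest coordinates in absolute value lies in its support. Moreover, for every set $J_1$ of $m$ indices disjoint from $J_0$ and every $\sigma\in\{-1,1\}^N$, there is a non-zero $v\in\ker A$ with*
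$$\langle\sigma,v\rangle=\langle\sigma,t\rangle,\qquad\operatorname{sgn}v_i=\operatorname{sgn}t_i\quad(i\notin J_1).$$

*Proof.* For a small $\eta_0>0$, with high probability:

1. $|Av|\ge\eta_0\sqrt n|v|$ whenever $v$ has at most $m_-$ non-zero coordinates;
2. $\sum_{i\in J}|\langle u,X_i\rangle-a\sigma_i|\ge\eta_0n$ for all $u\in S^{n-1}$, $a\in\mathbb R$, signs $\sigma$ and sets $J$ of size $m_+$.

To see this, work on $\mathcal B$. For (1), Theorem 2.1 bounds the probability that a fixed unit vector has $|Av|\le2\eta_0\sqrt n$ by $(C\eta_0)^n$, and a net of size $2^N(3M/\eta_0)^{m_-}$ suffices. For (2), only $|a|\le C_\alpha$ matters. For fixed data, the sum is at most $2\eta_0n$ with probability at most $(4\eta_0n)^{m_+}/m_+!\le(4e\eta_0)^{m_+}$, and a net of size $4^N(C_\alpha/\eta_0)^{n+1}$ suffices. Both union bounds tend to zero if $\eta_0$ is small.

Let $\eta\le\eta_0/2$ and $t'=t-t_{J_0}$. By (1), $\eta_0(1-|t'|)\le\eta+M|t'|$. So $|t'|\ge\eta_1:=\eta_0/(2M+2\eta_0)$, and $|t_i|\ge\eta_1/\sqrt N$ on $J_0$.

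Take $J=J_0\cup J_1$. The support function of
$$\{A\Delta:\ \operatorname{supp}\Delta\subset J,\ \langle\sigma,\Delta\rangle=0,\ \|\Delta\|_\infty\le1\}$$
is the minimum over $a$ of the sum in (2). Hence this set contains $\eta_0nB_2^n$. We can therefore solve $A\Delta=-At$ with $\operatorname{supp}\Delta\subset J$, $\langle\sigma,\Delta\rangle=0$ and $\|\Delta\|_\infty\le\eta/(\eta_0\sqrt n)$. For small $\eta$ this bound is less than $\eta_1/\sqrt N$, and $v=t+\Delta$ works. ∎

The last lemma supplies the sharp constant when $N\gg n$.

**Lemma 3.4.** *Suppose that $k\to\infty$ and $p=n/k\to\infty$, and let $Y=V_k/k$.*

(a) *For fixed $\lambda\in(0,1)$ there are a vector $\xi=\xi(Y)$ and a number $a=p/(1+\lambda)+o(p)$ such that*
$$\mathbb E(\langle\xi,X_i\rangle-a)^2\le C_\lambda p\quad(i\le k),\qquad\Lambda(\xi)\le a/2+o_P(p).$$

(b) *$\operatorname{dep}(Y)\ge\exp(-p/2-o_P(p))$.*

*Proof.* (a) Let
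$$J(x)=\sup_\xi\Big\{\langle\xi,x\rangle-\Lambda(\xi)-\frac\lambda2|\xi|^2\Big\}.$$
The maximizer $\xi(x)=\nabla J(x)$ solves $\nabla\Lambda(\xi)+\lambda\xi=x$. It vanishes at $0$, has Jacobian $(\nabla^2\Lambda(\xi)+\lambda)^{-1}$, and is $1/\lambda$-Lipschitz. Moreover, $\langle\xi,\nabla\Lambda(\xi)\rangle=\langle\xi,x-\lambda\xi\rangle\le|x|^2/(4\lambda)$.

Lemma 3.1 with $W=-\langle\xi,\cdot\rangle$ gives $\|\log\nabla^2\Lambda(\xi(x))\|_{\rm HS}\le C_\lambda|x|$. The function $z\mapsto(e^z+\lambda)^{-1}$ is Lipschitz, so the map $R(x)=\xi(x)-x/(1+\lambda)$ satisfies
$$\|DR(x)\|_{\rm HS}\le C_\lambda|x|,\qquad|R(x)|\le C_\lambda|x|.$$
The vector $Y$ is centered and log-concave, with covariance $\mathrm{Id}/k$. For $0\le s\le1$, Theorem 2.2 gives $\mathbb E|R(sY)-\mathbb ER(sY)|^2\le C_\lambda p/k$. Separating the mean of $R(sY)$, we deduce
$$\mathbb E|\langle Y,R(sY)\rangle|\le C_\lambda p/\sqrt k.$$
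Also $\mathbb E\big||Y|^2-p\big|\le Cp/\sqrt n$. Since $J(Y)=\int_0^1\langle Y,\xi(sY)\rangle\,ds$, we obtain, with errors in $L^1$,
$$\langle Y,\xi(Y)\rangle=\frac p{1+\lambda}+o(p),\qquad J(Y)=\frac p{2(1+\lambda)}+o(p).\tag{3.2}$$

Set $a=\mathbb E\langle Y,\xi(Y)\rangle$. The bound for $\Lambda(\xi)$ follows from $\Lambda(\xi)\le\langle Y,\xi\rangle-J(Y)$. By exchangeability, $\langle\xi,X_i\rangle$ has mean $a$. Its squared gradient with respect to $(X_1,\dots,X_k)$ is at most $2|\xi|^2+2|X_i|^2/(\lambda^2k)$. Theorem 2.2 gives the variance bound.

(b) The conditional law of $X_1$ given $V_k$ has mean $Y$. By the variational formula for entropy, its relative entropy with respect to $\mu$ is at least $\Lambda^*(Y)$. Thus $\mathbb E\Lambda^*(Y)$ is at most the mutual information
$$I(X_1;V_k)=\operatorname{Ent}(V_k)-\operatorname{Ent}(V_{k-1}).$$
These increments do not increase with $k$, by data processing. For $j=\lfloor(1-\delta)k\rfloor$ it follows that
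$$\mathbb E\Lambda^*(Y)\le\frac{\operatorname{Ent}(V_k)-\operatorname{Ent}(V_j)}{k-j}\le\frac{\frac n2\log(k/j)+D_j}{k-j}.$$
Using (2.3) and then letting $\delta\to0$, we get $\mathbb E\Lambda^*(Y)\le p/2+o(p)$. Since $\Lambda^*\ge J$ and (3.2) holds for every $\lambda$, this forces $\Lambda^*(Y)=p/2+o_P(p)$.

It remains to use an inequality of the type proved by Brazitikos and Chasapis [BC]:
$$(1-\delta)\log\frac1{\operatorname{dep}(x)}\le\Lambda^*(x)+\log\frac1\delta,\qquad0<\delta<1,$$
for $x$ in the interior of the support. To verify it, fix a unit vector $u$ and put $Z=\langle u,X\rangle$. The function $\omega(z)=-\log\mathbb P(Z\ge z)$ is convex. Since $e^{-\omega(Z)}$ is uniform on $[0,1]$, we have $\mathbb Ee^{(1-\delta)\omega(Z)}=1/\delta$. Bounding $\omega$ below by its tangent at $\langle u,x\rangle$ gives $(1-\delta)\omega(\langle u,x\rangle)\le\Lambda^*(x)+\log(1/\delta)$. Take the supremum over $u$. ∎

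## 4. The phase transition and the neighborliness of random polytopes

*Proof of Theorem 1.1.* The ratio in the theorem lies in $[0,1]$, and its expectation is the probability that $X_1,\dots,X_k$ span a face. This probability does not increase with $k$ or with $N$. We may therefore assume that $k\sim(1\mp\varepsilon)k_*$. Passing to subsequences, we may also assume that $N/n\to\alpha\in[1,\infty]$.

*Case $1<\alpha<\infty$.* Below the threshold, $\psi(k,N)\le(1-c)n$. By (2.2), Proposition 2.3 and Theorem 1.3, with high probability $|At|\ge c'\sqrt n$ on $\mathcal C_k\cap S^{N-1}$. So the points span a face.

Above the threshold, choose the parameter of Lemma 3.3 so small that $\psi(k-m,N-m)\ge(1+c)n$. Let $T$ consist of the unit vectors of $\mathcal C_k$ whose first $m$ coordinates vanish. By (2.2) and Proposition 2.3, $\inf_T|Gt|=0$ with high probability. This variable has variance at most one, so its mean is $O(1)$. Theorem 1.3 provides $t\in T$ with $|At|=o_P(\sqrt n)$. Lemma 3.3, with $J_1=\{1,\dots,m\}$ and $\sigma=(1,\dots,1)$, turns $t$ into a non-zero vector of $\ker A\cap\mathcal C_k$.

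*Case $\alpha=1$.* Here $k_*\sim n$. Above the threshold $k>n$, and there is no proper face. Below it, enlarge the sample to $\lceil(1+\varepsilon/2)n\rceil$ points and apply the previous case, using $k_*\ge2n-N$.

*Case $\alpha=\infty$.* Put $\ell=\log(N/n)$. Then $\ell\to\infty$ and $\ell=o(n)$, so Lemma 3.4 applies with $p\sim2\ell/(1\mp\varepsilon)$.

Above the threshold, Lemma 3.4(b) shows that $(N-k)\operatorname{dep}(Y)/n\to\infty$ in probability. Condition on $Y$ and apply Proposition 2.4 to disjoint blocks of the other points. With high probability $Y\in\operatorname{conv}\{X_{k+1},\dots,X_N\}$, so $X_1,\dots,X_k$ do not span a face.

Below the threshold, choose $\lambda>0$ so small that
$$\frac{1-2\lambda}{(1+\lambda)(1-\varepsilon)}>1+\frac\varepsilon2,$$
and take $\xi,a$ from Lemma 3.4(a). We have $z_+^2\le2e^z$. Hence, with high probability, for every $j>k$,
$$\mathbb E\big[(\langle\xi,X_j\rangle-(1-\lambda)a)_+^2\mid Y\big]\le2e^{\Lambda(\xi)-(1-\lambda)a}\le2e^{-(1+\varepsilon/2)\ell}.$$
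Since $Ne^{-(1+\varepsilon/2)\ell}=ne^{-\varepsilon\ell/2}=o(k)$, the vector $u=\xi/a$ satisfies
$$Q^2:=\sum_{i\le k}(\langle u,X_i\rangle-1)^2+\sum_{j>k}(\langle u,X_j\rangle-1+\lambda)_+^2=o_P(k).$$
Apply Lemma 3.2 with $I=\{1,\dots,k\}$, noting that $k_0\ge ck$. For every $v\in\ker A\cap\mathcal C_k$ we get
$$0=\sum_iv_i(\langle u,X_i\rangle-1)\le Q|v|-\lambda\sum_{j>k}v_j\le(Q-c\lambda\sqrt k)|v|.$$
With high probability this forces $v=0$. ∎

**Remark 4.1.** The theorem cannot be extended to $N=\lfloor e^n\rfloor$, where $k_*\to1/2$. Indeed, let the points be uniform in $B_2^n$. With high probability $|X_1|\ge1-n^{-1/2}$. The cap $\{x:\langle x,X_1\rangle\ge|X_1|^2\}$ then has measure at most $(2/\sqrt n)^{n/2}$. So $X_1$ is a vertex with high probability.

**Remark 4.2.** If $\mu$ is even, the probability that $X_1,\dots,X_k$ span a face of $S_N$ has the analogous transition. One replaces $\mathbb E(g-\tau)_+^2$ by $\mathbb E(|g|-\tau)_+^2$ in the definition of $\psi$. This is the Donoho–Tanner transition for $\ell_1$-minimization.

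The relevant cone is $\{v:\sum_{i\le k}v_i+\sum_{j>k}|v_j|\le0\}$. For $k\simeq N$, its parameter $\mathrm{sd}$ equals the modified $\psi$ up to $o(N)$ by [ALMT]. In Lemma 3.3 take $\sigma_i=1$ for $i\le k$, and $\sigma_jt_j=|t_j|$ for $j>k$. When $N/n\to\infty$, use $|\langle u,X_j\rangle|$ in the second sum of $Q^2$, which is possible because $\Lambda$ is even. The rest of the proof is unchanged.

*Proof of Theorem 1.2.* (a) Lemma 3.2 with $I=\emptyset$ shows that every non-zero $v\in\ker A$ and every set $J$ of $k\le ck_0$ indices satisfy
$$\|v_J\|_1\le\sqrt k\,|v|<\tfrac12\|v\|_1.$$
This is the null space criterion for the central $k$-neighborliness of $S_N$ [D]. If also $\sum v_i=0$, the negative coordinates carry half of $\|v\|_1$, so there are more than $k$ of them. Hence $\operatorname{nb}(K_N)\ge k$. If $k_0=0$ there is nothing to prove.

(b) Let $T_k$ be the set of unit vectors with zero sum and at most $k$ negative coordinates. Then $\operatorname{nb}(K_N)<k$ exactly when $\ker A$ meets $T_k$. Put $e_k=n^{-1/2}\,\mathbb E\inf_{T_k}|Gt|$, and take $m$ from Lemma 3.3. The following hold for any sequence $k=k(n)$, both for $\mu$ and for the Gaussian measure:

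- If $\mathbb P(\operatorname{nb}<k)$ is bounded away from zero, then $e_k\to0$, by Theorem 1.3.
- If $e_k\to0$, then $\operatorname{nb}<k+m$ with high probability, by Theorem 1.3 and Lemma 3.3.

Take the median $\nu$ to be an integer. The first statement for the Gaussian measure and the second for $\mu$ give $\operatorname{nb}(K_N)\le\nu+m$ with high probability.

Suppose that $\mathbb P(\operatorname{nb}(K_N)<\nu-m)$ stays away from zero along a subsequence. Exchanging the two measures, the Gaussian polytope would have $\operatorname{nb}<\nu$ with high probability. This contradicts the choice of $\nu$. Since $m/n$ can be taken arbitrarily small, (b) follows. ∎

## 5. The comparison with Gaussian matrices

We use Lindeberg's method at positive temperature, as in [OT], replacing whole vectors, as in [HL, MS]. The main task is to deal with the directions in which $\mu$ is far from normal. We measure non-normality by
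$$b(v)=\nabla\varphi(v)+\varphi(v)v\in\mathbb C^n,\qquad\varphi(v)=\mathbb Ee^{i\langle v,X\rangle},$$
which vanishes identically in the Gaussian case. For $0<\varepsilon<1$, put
$$U_\varepsilon=\big\{u\in B_2^n:\ |\langle u,b(v)\rangle|\le\varepsilon\text{ whenever }|v|\le1/\varepsilon\big\}.$$

**Lemma 5.1.** *Fix $m$. Let $|d|\le1$, let $u_1,\dots,u_m\in U_\varepsilon\cap d^\perp$, and let $\Gamma$ be a standard Gaussian vector independent of $X$. The bounded-Lipschitz distance between the laws of*
$$\big(\langle d,X\rangle,(\langle u_j,X\rangle)_{j\le m}\big)\quad\text{and}\quad\big(\langle d,X\rangle,(\langle u_j,\Gamma\rangle)_{j\le m}\big)$$
*tends to zero as $\varepsilon\to0$, uniformly in $n$, $\mu$ and the vectors.*

*Proof.* For $w=\sum_{j\ge1}a_ju_j$ we have $w\perp d$, so
$$\frac d{ds}\Big(e^{s^2|w|^2/2}\varphi(a_0d+sw)\Big)=e^{s^2|w|^2/2}\langle w,b(a_0d+sw)\rangle.$$
If $\sum_{j\ge0}|a_j|\le1/\varepsilon$, integration gives
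$$\big|\varphi(a_0d+w)-e^{-|w|^2/2}\varphi(a_0d)\big|\le\varepsilon\sum_{j\ge1}|a_j|.$$
The left side is the difference of the two characteristic functions. All coordinates have second moment at most one, so tightness and Lévy's theorem finish the proof. ∎

The next lemma shows that every vector comes close to a multiple of an element of $U_\varepsilon$ after removing boundedly many directions, taken from a list of subexponential size.

**Lemma 5.2.** *Fix $\varepsilon$ and let $q=\lceil64\varepsilon^{-6}\rceil$. There is a set $D\subset\mathbb R^n$ of cardinality $e^{o(n)}$, uniformly in $\mu$, with the following property. For every subspace $E$ and every $r\in\mathbb R^n$, there is a subspace $F$, spanned by $E$ and at most $q$ elements of $D$, such that*
$$h_{U_\varepsilon\cap E^\perp}(r)\ge|P_{F^\perp}r|-\varepsilon|r|.$$

*Proof.* We first show that $b(v)$ can be recovered from a very noisy observation of $v$. The Jacobian of $b$ is
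$$Db(v)=\mathbb E\big[(\mathrm{Id}-XX^T)e^{i\langle v,X\rangle}\big]+v\,\nabla\varphi(v)^T.$$
By (2.1), $\|Db(v)\|_{\rm HS}\le C+|v|$ and $|b(v)|\le1+|v|$. Fix $s>0$, and let $\zeta$ be centered Gaussian with covariance $(s/n)\mathrm{Id}$. Then
$$\mathbb Eb(v+\zeta)=\mathbb E\Big[\big(i(1+s/n)X+v\big)e^{i\langle v,X\rangle}e^{-s|X|^2/(2n)}\Big].$$
Since $\operatorname{Var}|X|^2\le Cn$, we have $\|e^{-s|X|^2/(2n)}-e^{-s/2}\|_2\le Cs/\sqrt n$. We use (2.1) for the mean of $b(v+\zeta)$, and the Gaussian Poincaré inequality for its fluctuation. This gives
$$\mathbb E\big|b(v+\zeta)-e^{-s/2}b(v)\big|\le C_{s,\varepsilon}/\sqrt n\qquad(|v|\le1/\varepsilon).\tag{5.1}$$

Let $b(v_1),\dots,b(v_m)$ be a maximal $\varepsilon^2/4$-separated subset of $\{b(v):|v|\le1/\varepsilon\}$, and let $J$ be a uniform random index. By (5.1), for large $n$ one can recover $J$ from $v_J+\zeta$ with probability at least $1/2$. The mutual information between these two variables is at most $n/(2s\varepsilon^2)$. Fano's inequality yields
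$$\log m\le\frac n{s\varepsilon^2}+2\log2.$$
As $s$ is arbitrary, $\log m=o(n)$. Let $D$ consist of the real and imaginary parts of the $b(v_j)$. They have norm at most $2/\varepsilon$.

We conclude by an energy increment argument, as in [FK]. Let $|r|=1$ and start with $F=E$. As long as some $z\in D$ has $|\langle P_{F^\perp}r,z\rangle|>\varepsilon^2/4$, add $z$ to $F$. Each step lowers $|P_{F^\perp}r|^2$ by at least $\varepsilon^6/64$, so there are at most $q$ steps.

At the end, $w=P_{F^\perp}r$ satisfies $|\langle w,b(v)\rangle|\le\varepsilon^2$ for all $|v|\le1/\varepsilon$. If $|w|\ge\varepsilon$, then $w/|w|\in U_\varepsilon\cap E^\perp$, which proves the claim. If $|w|<\varepsilon$, the claim is trivial. ∎

We first treat sets of vectors with small coordinates. From now on $N\le\alpha n$, and constants in $O(\cdot)$ depend only on $\alpha$.

**Proposition 5.1.** *Fix $L\ge1$ and $\delta\in(0,1)$. There are $c=c(\alpha,L,\delta)\in(0,\delta)$ and a family $\mathcal F$ of $e^{o(n)}$ subspaces of bounded dimension, depending on $\mu$, such that the following holds for large $n$. Suppose that*
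$$\emptyset\ne T\subset B_2^N\cap\tfrac L{\sqrt n}B_\infty^N,\qquad|y|\le M\sqrt n,\qquad\max_{F\in\mathcal F}|P_Fy|\le c\sqrt n.$$
*Then on $\mathcal B$, outside an event of probability $e^{-cn}$,*
$$\inf_{t\in T}|At+y|=\mathbb E\inf_{t\in T}|Gt+y|+O(\delta\sqrt n).$$

*Proof.* Passing to a $\delta$-net, we may assume that $T$ has at most $(3/\delta)^N$ points. Put $\beta=\alpha\delta^{-1}\log(3/\delta)$. For a matrix $B$, set
$$r_B(t)=\frac{Bt+y}{\sqrt n},\qquad\Phi(B)=\frac1n\log\sum_{t\in T}e^{-\beta n|r_B(t)|},\qquad\bar\Phi=\mathbb E\Phi(G).$$
Since $-\Phi(B)/\beta$ is within $\delta$ of $\min_T|r_B|$, it suffices to prove that $|\Phi(A)-\bar\Phi|\le5\beta\delta$.

There are absolute constants $c_1,C_1$ such that $\Lambda(\xi)\le C_1|\xi|^2$ for $|\xi|\le c_1$. Choose $\lambda\in(0,1)$ with $\lambda L\le c_1$ and $C_1\lambda\le\delta/2$, and put $\kappa=\lambda\delta/10$. For $|d|\le1$ and a convex set $U$ with $0\in U\subset B_2^n$, define
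$$\Phi_{U,d}(B)=\frac1n\log\sum_{t\in T}\exp\big(-\beta n\,h_U(r_B(t))+\lambda\sqrt n\,\langle d,At\rangle\big).$$
The last term involves $A$ even when $B=G$.

*Step 1: replacement.* We claim that there are $\varepsilon_0,c_2>0$ such that, whenever $\varepsilon\le\varepsilon_0$ and $U\subset U_\varepsilon\cap d^\perp$,
$$\mathbb P\big(\mathcal B\cap\{|\Phi_{U,d}(A)-\mathbb E\Phi_{U,d}(G)|>\kappa\}\big)\le2e^{-c_2n}.\tag{5.2}$$
Let $U'\subset U$ be a $\theta$-net with at most $(3/\theta)^n$ points, let $\chi$ be truncation to $[-R,R]$, and write $s_i=\sqrt n\,t_i$. If $B$ has columns $B_i$, put
$$\Psi(B)=\frac1n\log\sum_{t\in T}e^{\lambda\sum_is_i\chi(\langle d,X_i\rangle)}\Big(\sum_{u\in U'}e^{\gamma\left[\sum_is_i\chi(\langle u,B_i\rangle)+\sqrt n\langle u,y\rangle\right]}\Big)^{-\beta/\gamma}.$$
Using $|z-\chi(z)|\le z^2/R$ and $|s_i|\le L$, we get
$$|\Psi(B)-\Phi_{U,d}(B)|\le\frac{L(\beta\|B\|_{\rm op}^2+|A^Td|^2)}{Rn}+\beta\theta\max_T|r_B|+\frac\beta\gamma\log\frac3\theta .$$
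Fix $R,\theta,\gamma$ so that this is at most $\kappa/4$ on $\mathcal B$ when $B=A$, and at most $\kappa/4$ in expectation when $B=G$.

Changing one column alters $\Psi(A)$ by at most $2(\beta+1)LR/n$. By McDiarmid's inequality, $|\Psi(A)-\mathbb E\Psi(A)|\le\kappa/4$ with probability at least $1-2e^{-c_2n}$.

To compare the means, replace the columns of $B=A$ by those of $G$ one at a time, leaving the variables $\langle d,X_i\rangle$ in place. Condition on everything with index other than $i$. Up to an additive constant, $n\Psi$ equals
$$\log\sum_t\pi_t\,e^{\lambda s_i\chi(Z)}\Big(\sum_u\rho_t(u)e^{\gamma s_i\chi(W_u)}\Big)^{-\beta/\gamma},$$
where $\pi$ and $\rho_t$ are probability vectors, $Z=\langle d,X_i\rangle$ and $W_u=\langle u,B_i\rangle$.

Both sums lie in a fixed compact subinterval of $(0,\infty)$. Approximate $x^{-\beta/\gamma}$ and $\log x$ there by polynomials. To any prescribed accuracy, the expression becomes a linear combination of functions
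$$\exp\Big(a_0\chi(Z)+\sum_{j\le m}a_j\chi(W_{u_j})\Big).$$
Here $m$, the $|a_j|$ and the sum of the absolute values of the coefficients are bounded independently of $n$, $\pi$ and $\rho$. These functions are uniformly bounded and Lipschitz. By Lemma 5.1, if $\varepsilon$ is small, each replacement changes $n\,\mathbb E\Psi$ by at most $\kappa/(4\alpha)$. This proves (5.2).

Fix $\varepsilon\le\varepsilon_0$ with $2M\beta\varepsilon\le\kappa/3$, and take $D,q$ from Lemma 5.2. Let $\mathcal E$ and $\mathcal F$ be the families of subspaces spanned by at most $q$ and at most $2q$ elements of $D$, respectively. Put $U_E=U_\varepsilon\cap E^\perp$, and choose $c\le\min\{c_2/2,\kappa/(3\beta)\}$.

*Step 2: the Gaussian side.* We claim that for large $n$ and all $E\in\mathcal E$,
$$\bar\Phi\le\mathbb E\Phi_{U_E,0}(G)\le\bar\Phi+\kappa.\tag{5.3}$$
The first inequality holds because $h_{U_E}\le|\cdot|$. For the second, define $\Phi^F$ like $\Phi$, with $|P_{F^\perp}r_B|$ in place of $|r_B|$. By Lemma 5.2,
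$$\Phi_{U_E,0}(G)\le\max_{F\in\mathcal F}\Phi^F(G)+\beta\varepsilon\max_T|r_G|+o(1).$$
Each $\Phi^F$ is $\beta/\sqrt n$-Lipschitz. Gaussian concentration gives $\mathbb E\max_F\Phi^F(G)\le\max_F\mathbb E\Phi^F(G)+o(1)$.

By Jensen's inequality, $\Phi(G)\ge\Phi^F(G)-\beta\sum_t\pi_t|P_Fr_G(t)|$, where the probability weights $\pi_t$ depend only on $P_{F^\perp}G$. This matrix is independent of $P_FG$, so
$$\mathbb E\Phi^F(G)\le\bar\Phi+\beta\big(c+\sqrt{2q/n}\big).$$
Together with $\mathbb E\max_T|r_G|\le2M$, this proves (5.3).

For $|d|\le1$, independence of the columns gives $\mathbb Ee^{\lambda\sqrt n\langle d,At\rangle}\le e^{C_1\lambda^2n}$. Applying Jensen's inequality in $A$, we conclude that
$$\mathbb E\Phi_{U_E,d}(G)\le\bar\Phi+\kappa+C_1\lambda^2.\tag{5.4}$$

*Step 3: removing the restriction on the directions.* Apply (5.2) to the pair $(U_\varepsilon,0)$. Apply it also to all pairs $(U_E,d)$, where $E\in\mathcal E$ and $d$ runs over a $\frac12$-net of the unit sphere of $E$. There are $e^{o(n)}$ pairs, so all these estimates hold on $\mathcal B$ outside an event of probability $e^{-cn}$. In particular, by (5.3),
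$$\bar\Phi-\kappa\le\Phi_{U_\varepsilon,0}(A)\le\bar\Phi+2\kappa.\tag{5.5}$$
Hence $\Phi(A)\le\bar\Phi+2\kappa$.

Call $t$ *bad* if $|P_EAt|>2\delta\sqrt n$ for some $E\in\mathcal E$. In that case $\langle d,At\rangle>\delta\sqrt n$ for some $d$ in the corresponding net. Since $h_{U_\varepsilon}\ge h_{U_E}$, (5.2) and (5.4) give
$$\sum_{t\text{ bad}}e^{-\beta nh_{U_\varepsilon}(r_A(t))}\le\sum_{E,d}e^{n(\Phi_{U_E,d}(A)-\lambda\delta)}\le e^{n(\bar\Phi-3\kappa+o(1))}.$$
By (5.5), for large $n$ the vectors that are not bad contribute at least $\frac12e^{n(\bar\Phi-\kappa)}$ to the full sum. For such a vector, Lemma 5.2 with $E=\{0\}$ yields
$$h_{U_\varepsilon}(r_A(t))\ge|r_A(t)|-2\delta-c-2M\varepsilon\ge|r_A(t)|-4\delta.$$
Thus $\Phi(A)\ge\bar\Phi-\kappa-4\beta\delta-o(1)$, as required. ∎

*Proof of Theorem 1.3.* Fix $\delta\in(0,1)$. We choose constants $1=L_1<L_2<\cdots$, depending only on $\alpha$ and $\delta$. Given $L_j$, let $c_j$ and $\mathcal F_j$ be provided by Proposition 5.1.

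Consider the pairs $(I,v)$, where $I$ is a set of at most $n/L_{j+1}^2$ indices and $v$ belongs to a fixed $\delta$-net of the unit ball of $\mathbb R^I$. If $L_{j+1}$ is large enough, there are at most $e^{c_jn/2}$ pairs. We may also ensure that, with high probability, all of them satisfy
$$\big||Av|-\sqrt n|v|\big|\le\delta\sqrt n,\qquad|Av|\le M\sqrt n,\qquad\max_{F\in\mathcal F_j}|P_FAv|\le c_j\sqrt n.\tag{5.6}$$
The first two bounds follow from Proposition 2.2. For the third, that proposition gives $|Av|^2\le(1+c_j^2/3)n|v|^2$. On the other hand, (3.1) in $F^\perp$ and a union bound over $(I,v,F)$ give
$$|P_{F^\perp}Av|^2\ge(1-c_j^2/3)(n-\dim F)|v|^2 .$$
Subtracting proves the claim.

For each $t\in T$ there is $j\le\lceil\delta^{-2}\rceil$ such that the coordinates with $L_j<\sqrt n|t_i|\le L_{j+1}$ have total Euclidean norm at most $\delta$. Set these coordinates to zero. Let $I$ be the set of indices with $\sqrt n|t_i|>L_{j+1}$, and replace $t_I$ by a nearest point $v$ of the net.

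This moves $t$ by at most $2\delta$, so on $\mathcal B$ it changes $|At|$ by $O(\delta\sqrt n)$. It turns $T$ into a union of non-empty sets $v+T_{j,I,v}$, where $T_{j,I,v}\subset B_2^N\cap(L_j/\sqrt n)B_\infty^N$ is supported outside $I$.

Condition on the columns indexed by $I$. Whenever $y=Av$ satisfies (5.6), apply Proposition 5.1 to the remaining columns. The exceptional probabilities sum to at most $\sum_je^{-c_jn/2}=o(1)$. By rotation invariance, $\mathbb E\inf_{T_{j,I,v}}|Gt+y|$ is a $1$-Lipschitz function of $|y|$ alone. Therefore, with high probability,
$$\inf_{t\in T}|At|=\min_{j,I,v}\ \mathbb E\inf_{t\in T_{j,I,v}}\big|Gt+\sqrt n|v|e_1\big|+O(\delta\sqrt n),$$
where $e_1$ is a fixed unit vector.

The minimum on the right does not depend on $\mu$, so the same estimate holds for $\inf_T|Gt|$. The latter variable has variance at most one and may be replaced by its mean. Since $\delta$ is arbitrary, the theorem follows. ∎
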